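# Averaging and inertial manifolds for the Navier–Stokes equations with no-slip boundary conditions on a hemisphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Navier–Stokes equations on a (possibly rotating) hemisphere, with the no-slip condition on the equator. For every viscosity and every smooth time-independent force we construct an inertial manifold. It is a positively invariant Lipschitz graph over finitely many Stokes modes, it contains the global attractor, and it tracks all solutions exponentially. The gaps in the Stokes spectrum are at most of order $\lambda^{1/4}$, whereas the classical theory requires a large multiple of $\lambda^{1/2}$.

## 1. Introduction

Let $\Omega=\{x\in\mathbb R^3: |x|=1,\ x_3>0\}$. This paper deals with the system

$$
\begin{cases}
u_t+\nabla_uu+c_0\,x_3\,(x\times u)+\nabla p=\nu(\Delta_H+c_1)u+f,\quad \operatorname{div}u=0&\text{in }\Omega,\\
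u=0&\text{on }\partial\Omega .
\end{cases}\tag{1.1}
$$

Here $u$ is a tangent vector field, $\nu>0$, $c_0\in\mathbb R$ is the Coriolis parameter, and $f\in C^\infty(\overline\Omega)$. The choices $c_1=0,1,2$ give the Hodge, Bochner and deformation Laplacians.

The system generates a semiflow with a compact global attractor. An *inertial manifold* is a finite-dimensional Lipschitz manifold which contains the attractor, is positively invariant, and attracts all solutions exponentially. When it exists, the long-time dynamics is exactly that of a finite system of ordinary differential equations with Lipschitz right-hand side.

The notion is due to Foias, Sell and Temam [2]. For a nonlinearity containing first derivatives, their construction needs gaps $\lambda_{N+1}-\lambda_N\ge L\lambda_N^{1/2}$ in the spectrum of the linear part, with $L$ large. The spatial averaging method of Mallet-Paret and Sell [8] works with smaller gaps. It covers several regularized fluid models (see [4]), but not the Navier–Stokes equations themselves, for which the existence of an inertial manifold is a long-standing problem [12, 17]. The proofs proposed in the 1990s for the torus and the sphere were shown to be incorrect by Kostianko and Zelik [6].

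Recently Ingimarson, Kukavica and Xu [3] solved the problem on the whole sphere. There the eigenvalues are $n(n+1)$, so the gaps have the right order $\lambda^{1/2}$ and only the constant is too small. They overcome this by a change of variables, after which the large part of the transport term is skew-symmetric and preserves each eigenspace. Changes of variables had been used before in one space dimension by Kukavica [7] and by Kostianko and Zelik [5].

Our purpose is to treat a fluid bounded by a no-slip wall. We prove (Theorem 4.4) that, for all $\nu$, $c_0$, $f$ and every sufficiently large integer $\ell$, system (1.1) has an inertial manifold which is a graph over the first $\ell(\ell-1)/2$ Stokes modes and tracks all solutions at the rate $\nu\ell^2$. To our knowledge, this is the first domain with a no-slip boundary for which inertial manifolds are obtained at all Reynolds numbers.

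With the free-slip condition, flows in $\Omega$ would simply be symmetric flows on the sphere. The no-slip condition admits no such reflection, and it changes the spectrum drastically. The eigenvalue $n(n+1)$ spreads into a cluster which fills almost the whole interval down to $(n-1)n$. Only gaps of order $\lambda^{1/4}$ survive. Hence a first order error term cannot be neglected, however small its coefficient.

We use the fact that the two edges of a gap consist of different modes. Those just below the gap meet the wall at a right angle. For them, and for all transversal modes, we remove the coupling between clusters by averaging along the periodic billiard trajectories, in the spirit of Weinstein [16]. The modes just above the gap glide along the wall. For them we do not average: the velocity vanishes on the wall, and this compensates for the narrowness of the gap. The outcome is a cone inequality, as in [8, 17], valid near the attractor. We extend it to the whole space by Kirszbraun's theorem, following an idea of Minty [10] for monotone operators, so no cut-off of the nonlinearity is needed.

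Section 2 contains the functional setting and a description of the Stokes spectrum. In Section 3 we average the transport term. In Section 4 we transform the nonlinear equation and construct the manifold. The geometry of the hemisphere is essential to the proof, and we make no claim about planar domains or the flat torus.

## 2. Preliminaries

After rescaling $u$ and $t$ we may assume $\nu=1$. We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the inner product and norm of $L^2(\Omega)$. Put $\nabla^\perp\psi=\nabla\psi\times x$. Then $\operatorname{curl}\nabla^\perp=-\Delta$, and $(g,\nabla^\perp\psi)=(\operatorname{curl}g,\psi)$ whenever $g,\psi\in H^1$ and one of them vanishes on $\partial\Omega$. The usual spaces of solenoidal fields are

$$H=\nabla^\perp H^1_0(\Omega),\qquad V=\nabla^\perp H^2_0(\Omega).$$

We always write $\omega=\operatorname{curl}w$ and $\omega'=\operatorname{curl}w'$, and we give $V$ the inner product $\langle w,w'\rangle=(\omega,\omega')$. Adjoints and operator norms refer to this inner product.

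The Stokes operator $A$ is defined by $(Aw,w')=\langle w,w'\rangle$. Elliptic regularity for the clamped bi-Laplacian gives $D(A)=H^2\cap V$, with equivalent norms. Moreover,

$$Aw=\nabla^\perp(\omega-h),\tag{2.1}$$

where $h$ is the harmonic function with the same trace as $\omega$. We set $\|w\|_s=\|A^{(s+1)/2}w\|$, so that $s=-1,0,1$ correspond to $H$, $V$, $D(A)$. For $g\in H$ and $w\in D(A)$ we put $\langle g,w\rangle=(g,Aw)$.

Projecting (1.1) onto $H$, and keeping the name $f$ for the projected force, we obtain

$$u_t=\mathcal F(u):=f-Au-B(u,u)-B_0u.\tag{2.2}$$

Here $B(u,w)$ is the projection of $\nabla_uw$, the operator $B_0$ is bounded on $H$, and

$$\|B(u,w)\|_{-1}+\|B(w,u)\|_{-1}\le C\|u\|_0\|w\|_1.\tag{2.3}$$

The first eigenvalue of $A$ is $6>c_1$ (see Proposition 2.2), so the equation is dissipative. We use the following classical facts [1, 14]. Their proofs rely only on the energy identity, Sobolev inequalities and Stokes regularity, and are the same as for a smooth planar domain.

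1. Equation (2.2) generates a semiflow $S(t)$ on $H$. Solutions starting in $V$ belong to $L^2(0,t_0;D(A))\cap H^1(0,t_0;H)\subset C([0,t_0];V)$ for every $t_0$. In this space they depend on the datum in a Lipschitz way on bounded subsets of $V$.
2. There is a global attractor $\mathcal A$. It is compact in $V$, consists of complete trajectories, and attracts the bounded subsets of $H$ in the norm of $V$.
3. The sets $\mathcal A$ and $\mathcal F(\mathcal A)$ are bounded in $H^s\cap V$ for every $s$.

For $u\in V\cap C^2(\overline\Omega)$, define $T(u):D(A)\to V$ by

$$\langle T(u)w,w'\rangle=(u\cdot\nabla\omega,\omega').$$

This operator is skew-symmetric, and $\|T(u)w\|_0\le C\|u\|_{C^0}\|w\|_1$. In spite of the wall, it is the principal part of $B(u,\cdot)$.

**Lemma 2.1.** *For $w\in D(A)$ we have $\|B(u,w)-T(u)w\|_{-1}\le C\|u\|_{C^2}\|w\|_{-1}$.*

*Proof.* We have $\operatorname{curl}(\nabla_uw+\nabla_wu)=u\cdot\nabla\omega+w\cdot\nabla\operatorname{curl}u$. Let $w'\in D(A)$, and let $h'$ be as in (2.1). Then

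$$\langle B(u,w)-T(u)w,w'\rangle=-(\nabla_wu,Aw')+(w\cdot\nabla\operatorname{curl}u,\omega'-h')-(u\cdot\nabla\omega,h').$$

The first two terms are bounded by $C\|u\|_{C^2}\|w\|_{-1}\|w'\|_1$. For the third, note that $|u|\le C\|u\|_{C^1}x_3$, while interior estimates for harmonic functions give $\|x_3\nabla^2h'\|\le C\|\nabla h'\|$. Hence $u\cdot\nabla h'\in H^1$, and

$$|(u\cdot\nabla\omega,h')|=|(\omega,u\cdot\nabla h')|=|(w,\nabla^\perp(u\cdot\nabla h'))|\le C\|u\|_{C^1}\|w\|_{-1}\|\nabla h'\|.$$

Finally, $\|\nabla h'\|\le\|\nabla\omega'\|\le C\|w'\|_1$. ∎

We now compute the spectrum of $A$. Until the end of Section 3 the spaces are complexified. A similar computation for the scalar Robin Laplacian was made by Rudnick and Wigman [13].

For an integer $m\ge0$ and a real $\sigma\ge m$, let

$$p_\sigma^m=\Big((2\sigma+1)\frac{\Gamma(\sigma+m+1)}{\Gamma(\sigma-m+1)}\Big)^{1/2}\mathsf P_\sigma^{-m},$$

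where $\mathsf P$ is the Ferrers function. Up to a factor, $p=p_\sigma^m$ is the only solution bounded at $t=1$ of

$$-((1-t^2)p')'+\frac{m^2}{1-t^2}\,p=\sigma(\sigma+1)p.\tag{2.4}$$

Let $\varphi$ be the longitude. For $m\in\mathbb Z$ put

$$Y_\sigma^m=(2\pi)^{-1/2}(-1)^{\max(m,0)}p_\sigma^{|m|}(x_3)e^{im\varphi}.$$

These are spherical harmonics of real degree, and they are smooth on $\overline\Omega$.

Let $q(t)=\sqrt2\,\Gamma(\frac t2+1)/\Gamma(\frac{t+1}2)$ for $t>-1$. We have $q(t)q(t+1)=t+1$ and $0<q'/q\le1/(t+1)$. Hence $t\le q(t)^2\le t+1$. Set

$$\xi_\sigma=q(\sigma-|m|)\,q(\sigma+|m|),\qquad \beta_\sigma=\tfrac\pi2(\sigma-|m|).$$

Then

$$\sigma^2-m^2\le\xi_\sigma^2\le(\sigma+1)^2-m^2,\qquad 0<\partial_\sigma\log\xi_\sigma\le\frac2{\sigma-|m|+1}.\tag{2.5}$$

The values of the Ferrers functions at the origin [11, §14.5(i)], together with the reflection and duplication formulas for $\Gamma$, give

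$$p(0)=\Big(\frac{2(2\sigma+1)}{\pi\xi_\sigma}\Big)^{1/2}\cos\beta_\sigma,\qquad p'(0)=\Big(\frac{2(2\sigma+1)\xi_\sigma}{\pi}\Big)^{1/2}\sin\beta_\sigma .\tag{2.6}$$

Green's formula for (2.4) now yields, with $r=(\xi_\sigma/\xi_{\sigma'})^{1/2}$,

$$(Y_\sigma^m,Y_{\sigma'}^m)=\frac2\pi\,\frac{\sqrt{(2\sigma+1)(2\sigma'+1)}}{\sigma+\sigma'+1}\cdot\frac{r\sin\beta_\sigma\cos\beta_{\sigma'}-r^{-1}\cos\beta_\sigma\sin\beta_{\sigma'}}{\sigma-\sigma'}.\tag{2.7}$$

Let $\mathcal I=\{(n,m)\in\mathbb Z^2: n-|m|\in\{2,4,6,\dots\}\}$. For $a=(n,m)\in\mathcal I$ put

$$\alpha_a=(1-|m|/n)^{1/2}.$$

This number is comparable to the angle at which the corresponding mode meets the wall.

**Proposition 2.2.** *The space $V$ has an orthonormal basis $(e_a)_{a\in\mathcal I}$ such that*

$$Ae_a=\lambda_ae_a,\qquad\lambda_a=\sigma_a(\sigma_a+1),\qquad\operatorname{curl}e_a=Y_{\sigma_a}^m/\|Y_{\sigma_a}^m\|.$$

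*Moreover:*

1. *$n-1+\alpha_a/4\le\sigma_a\le n$, and $\sigma_a=n$ if $m=0$;*
2. *$\sigma_a\le n-1/8$ if $|m|\ge n/2$;*
3. *$\sigma_a=n-\frac2\pi\arcsin(|m|/n)+O\big((n\alpha_a)^{-1}\big)$;*
4. *$\|x_3\operatorname{curl}e_a\|\le C\alpha_a$.*

*Proof.* The operator curl maps $V$ isometrically onto the orthogonal complement of the harmonic functions in $L^2$. A field $w\in V$ satisfies $Aw=\lambda w$ exactly when $-\Delta\omega=\lambda\omega$. We separate variables, assume $m\ge0$ by symmetry, and write $\lambda=\sigma(\sigma+1)$ with $\sigma>0$. The eigenvalue condition is that $\mathsf P_\sigma^{-m}$ be orthogonal on $(0,1)$ to the harmonic profile $(\frac{1-t}{1+t})^{m/2}$.

For $\sigma\le m$ this is impossible. Indeed, $\mathsf P_\sigma^{-m}$ is a positive multiple of
$$(1-t^2)^{m/2}\,{}_2F_1\big(m-\sigma,m+\sigma+1;m+1;\tfrac{1-t}2\big),$$
which is then positive.

For $\sigma>m$, Green's formula turns the condition into $p'(0)+mp(0)=0$. By (2.6) this reads $\xi_\sigma\tan\beta_\sigma=-m$. The left side equals $p'(0)/p(0)$, whose derivative in $\lambda$ is $p(0)^{-2}\int_0^1p^2>0$. So there is exactly one root in $(n-1,n]$ for each $n=m+2,m+4,\dots$, and there are no others. The root satisfies

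$$\sigma=n-\tfrac2\pi\arctan(m/\xi_\sigma).$$

By (2.5) we have $n\alpha_a/2\le\xi_\sigma\le2n$ and $\xi_\sigma=(n^2-m^2)^{1/2}+O(\alpha_a^{-1})$. Since $\frac2\pi\arctan t\ge t/2$ on $[0,1]$, properties (1)–(3) follow.

For (4) we may assume $m\ge n/2$. Normalize $p$ in $L^2(0,1)$ and put $I=\int_0^1t^2p^2$. Multiplying (2.4) by $t^2p$ and integrating, we get

$$\int_0^1(1-t^2)\big(|(tp)'|^2-p^2\big)+m^2\int_0^1\frac{t^2p^2}{1-t^2}=\lambda I .$$

Therefore $m^2I^2\le m^2\int_0^1t^4p^2\le(\lambda-m^2)I+1$. It follows that $I\le(\lambda-m^2)/m^2+1/m\le C\alpha_a^2$. ∎

*Remark.* We have $\alpha_a^2\ge2/n$. By (1), consecutive clusters are separated by a gap of length at least $c\lambda^{1/4}$. By (3), the numbers $\sigma_{(n,m)}$ are $O(n^{-1/2})$-dense in $[n-1,n]$, so no gap is longer than $C\lambda^{1/4}$.

Fix a large integer $\ell$. Let $P^-$ be the projection onto the modes with $n\le\ell$, and let $P^+=I-P^-$. The rank of $P^-$ is $\ell(\ell-1)/2$. Put

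$$\theta=\ell(\ell+1)+\tfrac14\ell^{1/2},\qquad d_a=|\lambda_a-\theta|.$$

By Proposition 2.2, $\lambda_a<\theta$ exactly when $n\le\ell$, and

$$
\begin{aligned}
d_a&\ge c\,\ell^{1/2}(1+|n-\ell|)&&\text{for all }a,\\
d_a&\ge\tfrac14\ell\,\max\{\alpha_a,\ n-\ell-1\}&&\text{if }n>\ell,\\
d_a&\ge\tfrac18\ell&&\text{if }n\le\ell\text{ and }|m|\ge\ell/2 .
\end{aligned}\tag{2.8}
$$

We introduce on $D(A)$ and $H$ the mutually dual norms

$$\|w\|_\theta=\||A-\theta|^{1/2}w\|_0,\qquad\|g\|_\theta^*=\||A-\theta|^{-1/2}g\|_0 .$$

Since $d_a\ge c\ell^{1/2}$, $\lambda_ad_a\ge c\ell^2$ and $\lambda_a/d_a\le1+\theta/d_a$, we have

$$\|w\|_{-1}\le C\ell^{-1}\|w\|_\theta,\qquad\|w\|_0\le C\ell^{-1/4}\|w\|_\theta,\qquad\|w\|_1\le C\ell^{3/4}\|w\|_\theta.\tag{2.9}$$

By duality,

$$\|g\|_\theta^*\le C\ell^{-1/4}\|g\|_0,\qquad\|g\|_\theta^*\le C\ell^{3/4}\|g\|_{-1}.\tag{2.10}$$

## 3. Averaging of the transport term

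In this section $u\in V$ is real, $\|u\|_{C^{10}}\le C_1$, and $T=T(u)$. We fix $\delta\in(0,1/20)$ and take $\ell$ large in terms of $\delta$. Constants $C$ depend only on $C_1$. Constants $C_\delta$, and those in $O_\delta$, may also depend on $\delta$. None of them depends on $\ell$.

We write $\langle t\rangle=1+|t|$, $a=(n_a,m_a)$ and $T_{ab}=\langle Te_b,e_a\rangle$. Let

$$\mathcal W=\{a\in\mathcal I:|n_a-\ell|\le\delta\ell\},\qquad\mathcal W_0=\{a\in\mathcal W:|m_a|\le(1-2\delta)\ell\}.$$

Let $\Pi$ be the projection onto the modes in $\mathcal W$, and put $T_{\mathcal W}=\Pi T\Pi$. The norm of $T_{\mathcal W}$ is at most $C\ell$.

The first step is to show that, for transversal modes, the matrix of $T$ varies slowly along its diagonals.

**Lemma 3.1.** *Write $a-b=(j,k)$. For $a,b\in\mathcal W$ we have $|T_{ab}|\le C\ell\langle k\rangle^{-4}$. Moreover, there are functions $\tau_{jk}$ on $\mathbb R^2$ with*

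$$\sup|\tau_{jk}|\le C\langle j\rangle^{-1}\langle k\rangle^{-4},\qquad\operatorname{Lip}\tau_{jk}\le C_\delta\langle j\rangle^{-1}\langle k\rangle^{-4},$$

*such that $|T_{ab}-\ell\,\tau_{jk}(b/\ell)|\le C_\delta$ for $a,b\in\mathcal W_0$.*

*Proof.* Only the $k$-th Fourier component of $u$ with respect to rotations about the $x_3$-axis contributes to $T_{ab}$. This component is bounded by $C\langle k\rangle^{-4}$, which proves the first assertion.

Let $L=-i\,x\times\nabla$. Then $u\cdot\nabla=iF\cdot L$, where $F=x\times u$. We extend $F$ to a function on $\mathbb R^3$, supported in a fixed ball, with $\|F\|_{C^{10}}\le C$. We use the standard relations

$$
\begin{aligned}
L_3Y_\sigma^m&=mY_\sigma^m,\qquad (L_1\pm iL_2)Y_\sigma^m=\sqrt{(\sigma\mp m)(\sigma\pm m+1)}\;Y_\sigma^{m\pm1},\\
x_3Y_\sigma^m&=\sqrt{\tfrac{(\sigma+1)^2-m^2}{(2\sigma+1)(2\sigma+3)}}\;Y_{\sigma+1}^m+\sqrt{\tfrac{\sigma^2-m^2}{(2\sigma-1)(2\sigma+1)}}\;Y_{\sigma-1}^m,\\
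(x_1\pm ix_2)Y_\sigma^m&=\mp\sqrt{\tfrac{(\sigma\pm m+1)(\sigma\pm m+2)}{(2\sigma+1)(2\sigma+3)}}\;Y_{\sigma+1}^{m\pm1}\pm\sqrt{\tfrac{(\sigma\mp m)(\sigma\mp m-1)}{(2\sigma-1)(2\sigma+1)}}\;Y_{\sigma-1}^{m\pm1}.
\end{aligned}\tag{3.1}
$$

They hold for real $\sigma\ge|m|+2$, because the recurrence relations of the Ferrers functions do not require an integer degree [11, §14.10].

Fix $b=(n,m)\in\mathcal W_0$, and put $\sigma=\sigma_b$ and $y=m/n$. Then $|y|\le1-\delta$. For a smooth function $g(t_1,t_2)$ on the two-torus, with Fourier coefficients $\hat g(h,k)$, define

$$\mathcal Eg=\sum_{|h|,|k|\le\delta\ell/4}\hat g(h,k)\,Y_{\sigma+h}^{m+k}.$$

All harmonics $Y_{\sigma'}^{m'}$ occurring below satisfy $\sigma'-|m'|\ge\delta\ell/3$ and $\sigma'\le2\ell$. For such harmonics, (2.5) and (2.7) give

$$(Y_{\sigma'}^{m'},Y_{\sigma''}^{m'})=\mathsf s(\sigma'-\sigma'')+O_\delta(\ell^{-1}),\qquad\mathsf s(t)=\frac{\sin(\pi t/2)}{\pi t/2}.\tag{3.2}$$

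By continuity this includes the case $\sigma'=\sigma''$, so their norms are $1+O_\delta(\ell^{-1})$.

Define real unit vectors $X$ and $\Lambda$, depending on $(t_1,t_2)$, by

$$X_1+iX_2=-e^{it_2}(y\cos t_1+i\sin t_1),\qquad X_3=\sqrt{1-y^2}\,\cos t_1,$$

$$\Lambda=\big(\sqrt{1-y^2}\,\cos t_2,\ \sqrt{1-y^2}\,\sin t_2,\ y\big).$$

The first line of (3.1) gives $LY_\sigma^m=n\,\mathcal E\Lambda+O_\delta(1)$ in $L^2$. The coefficients in the other two lines, evaluated at $(\sigma+h,m+k)$, differ from the Fourier coefficients of $X_3$ and $X_1\pm iX_2$ by $O_\delta((1+|h|+|k|)/\ell)$. The terms at the edge of the sum defining $\mathcal E$ obey the same bound, since there $|h|+|k|\ge\delta\ell/5$. Hence, componentwise,

$$\|x\,\mathcal Eg-\mathcal E(Xg)\|\le C_\delta\ell^{-1}\sum_{h,k}(1+|h|+|k|)|\hat g(h,k)|\le C_\delta\ell^{-1}\|g\|_{C^4}.$$

For $\zeta\in\mathbb R^3$, we apply this estimate to the derivative of $e^{-is\zeta\cdot x}\mathcal E(e^{is\zeta\cdot X}g)$ with respect to $s\in[0,1]$. We obtain

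$$\|e^{i\zeta\cdot x}\mathcal Eg-\mathcal E(e^{i\zeta\cdot X}g)\|\le C_\delta\ell^{-1}(1+|\zeta|)^5\|g\|_{C^4}.$$

Since $|\hat F(\zeta)|\le C(1+|\zeta|)^{-10}$, Fourier inversion yields

$$u\cdot\nabla Y_\sigma^m=in\,\mathcal E\big(F(X)\cdot\Lambda\big)+O_\delta(1)\quad\text{in }L^2.\tag{3.3}$$

Let $c_{hk}(y)$ be the Fourier coefficients of $F(X)\cdot\Lambda$. They satisfy

$$|c_{hk}|\le C\langle h\rangle^{-3}\langle k\rangle^{-4},\qquad|\partial_yc_{hk}|\le C_\delta\langle h\rangle^{-3}\langle k\rangle^{-4}.$$

On the rectangle $|z_1-1|\le\delta$, $|z_2|\le1-2\delta$, define

$$\tau_{jk}(z)=iz_1\sum_{h\in\mathbb Z}c_{hk}(z_2/z_1)\,\mathsf s(h-j).$$

Extend $\tau_{jk}$ to $\mathbb R^2$ by composing with the nearest point projection onto the rectangle. The stated bounds follow from $|\mathsf s(t)|+|\mathsf s'(t)|\le C\langle t\rangle^{-1}$ and $\langle j\rangle\le\langle h\rangle\langle h-j\rangle$.

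Now let $a\in\mathcal W_0$. If $|k|>\delta\ell/4$, both $T_{ab}$ and $\ell\tau_{jk}$ are $O_\delta(1)$. Otherwise, (3.2) and (3.3) give

$$T_{ab}=in\sum_{|h|\le\delta\ell/4}c_{hk}(y)\,\mathsf s(\sigma_b+h-\sigma_a)+O_\delta(1).$$

By Proposition 2.2,

$$|\sigma_a-\sigma_b-j|\le\min\{1,\ C_\delta(1+|j|+|k|)/\ell\}.\tag{3.4}$$

Consequently $|\mathsf s(\sigma_b+h-\sigma_a)-\mathsf s(h-j)|\le C_\delta\langle h\rangle\langle k\rangle/\ell$. Summing over $h$, and noting that the terms with $|h|>\delta\ell/4$ contribute $O_\delta(\ell^{-1})$ to $\ell\tau_{jk}$, we conclude. ∎

We can now define the averaging transformation. Choose a Lipschitz function $\chi:\mathbb R^2\to[0,1]$, even in $z_2$, such that

- $\chi=1$ on $\{|z_1-1|\le\delta/2,\ |z_2|\le1-4\delta\}$;
- $\chi=0$ outside $\{|z_1-1|\le\delta,\ |z_2|\le1-3\delta\}$.

Put $\chi_a=\chi(a/\ell)$. Define $Z$ and $Q=Q(u)$ by

$$Z_{ab}=\chi_a\chi_bT_{ab},\qquad Q_{ab}=\frac{Z_{ab}}{\lambda_b-\lambda_a}\qquad\text{if }n_a\ne n_b,$$

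and $Z_{ab}=Q_{ab}=0$ if $n_a=n_b$. Both operators preserve real fields. The operator $Z$ is skew-adjoint, with norm at most $2\|T_{\mathcal W}\|$. The operator $Q=\Pi Q\Pi$ is self-adjoint and linear in $u$, and

$$[A,Q]=-Z.\tag{3.5}$$

We regard matrices as indexed by the lattice $\mathbb L=\{(n,m):n-m\text{ even}\}$, extending them by zero. We set

$$N_1(M)=\sum_{\gamma\in\mathbb L}\ \sup_{a-b=\gamma}|M_{ab}|,\qquad N_\infty(M)=\sum_{k\in\mathbb Z}\ \sup_{m_a-m_b=k}|M_{ab}|.$$

The norm $N_1$ is submultiplicative and dominates the operator norm. Moreover,

$$N_\infty(MM'),\ N_\infty(M'M)\le N_1(M)N_\infty(M').\tag{3.6}$$

Let $w=\Pi w$ have coefficients $w_{nm}$. The first line of (2.8) and the Cauchy–Schwarz inequality give $\sum_m(\sum_n|w_{nm}|)^2\le C\ell^{-1/2}(\log\ell)\|w\|_\theta^2$. Hence, if $M=\Pi M\Pi$,

$$\|Mw\|_\theta^*\le C\ell^{-1/2}(\log\ell)\,N_\infty(M)\,\|w\|_\theta .\tag{3.7}$$

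Thus errors need only be estimated entry by entry, with no decay in $j$.

**Lemma 3.2.** *There is an absolute constant $C_0$ such that $N_1(Q)\le C_0\|u\|_{C^{10}}$ for $\ell\ge\ell_0(\delta)$. Moreover,*

$$N_\infty([Q,T_{\mathcal W}])+N_\infty([Q,Z])\le C_\delta\,\ell^{1/4}\log\ell .$$

*Proof.* For $a,b\in\mathbb L$ with $a-b=(j,k)$, put

$$T^0_{ab}=\ell\,\tau_{jk}(b/\ell),\qquad Z^0_{ab}=\chi_a\chi_bT^0_{ab},\qquad Q^0_{ab}=-\frac{Z^0_{ab}}{2n_bj},$$

with the convention that $Z^0_{ab}=Q^0_{ab}=0$ if $j=0$ or $\chi_a\chi_b=0$. Then $|Q^0_{ab}|\le C\langle j\rangle^{-2}\langle k\rangle^{-4}$, so $N_1(Q^0)\le C$.

Suppose that $a,b\in\mathcal W$ and that $\chi_a\neq0$ or $\chi_b\ne0$. Then either $a,b\in\mathcal W_0$ or $|k|\ge\delta\ell$. In both cases Lemma 3.1 gives

$$|T_{ab}-T^0_{ab}|\le C_\delta\min\{1,\ell\langle k\rangle^{-4}\}.\tag{3.8}$$

The sum of the right side over $k$ is at most $C_\delta\ell^{1/4}$.

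For $a,b\in\mathcal W_0$ with $j\neq0$, Proposition 2.2(1) and (3.4) give

$$|\lambda_a-\lambda_b|\ge\ell|j|/C_\delta,\qquad\lambda_a-\lambda_b=2n_bj+O_\delta(j^2+|k|).$$

Therefore

$$|Q_{ab}-Q^0_{ab}|\le C_\delta\ell^{-1}\langle j\rangle^{-1}\big(\min\{1,\ell\langle k\rangle^{-4}\}+\langle k\rangle^{-3}\big).$$

These entries vanish for $|j|>\ell$, so

$$N_1(Q-Q^0)\le C_\delta\ell^{-3/4}\log\ell.\tag{3.9}$$

Taking $C_1=1$ and using linearity in $u$, we obtain the first assertion.

Next, a translation of both indices by $\gamma\in\mathbb L$ changes $T^0_{ab}$ and $Z^0_{ab}$ by at most $C_\delta|\gamma|\langle j\rangle^{-1}\langle k\rangle^{-4}$. It changes $Q^0_{ab}$ by at most $C_\delta\ell^{-1}|\gamma|\langle j\rangle^{-2}\langle k\rangle^{-4}$. We have

$$[Q^0,T^0]_{ab}=\sum_{\gamma+\gamma'=a-b}\big(Q^0_{a,b+\gamma'}\,T^0_{b+\gamma',b}-Q^0_{b+\gamma,b}\,T^0_{a,b+\gamma}\big).$$

In each term, the two entries of $Q^0$ differ by the translation $\gamma'$, and those of $T^0$ by the translation $\gamma$. With $\gamma=(j_1,k_1)$ and $\gamma'=(j_2,k_2)$, the term is thus bounded by

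$$\frac{C_\delta(|\gamma|+|\gamma'|)}{\langle j_1\rangle^{2}\langle j_2\rangle\langle k_1\rangle^{4}\langle k_2\rangle^{4}}\le C_\delta\,\frac{\langle j_1\rangle^{-2}+\langle j_2\rangle^{-2}}{\langle k_1\rangle^{3}\langle k_2\rangle^{3}}.$$

Summing first with $j_1+j_2$ fixed, and then over $k_1,k_2$, we get $N_\infty([Q^0,T^0])\le C_\delta$. Finally,

$$[Q,T_{\mathcal W}]=[Q-Q^0,T_{\mathcal W}]+\Pi[Q^0,T_{\mathcal W}-T^0]\Pi+\Pi[Q^0,T^0]\Pi .$$

We have $N_\infty(T_{\mathcal W})\le C\ell$, and the middle term involves only entries covered by (3.8). So (3.6) and (3.9) give the bound for $[Q,T_{\mathcal W}]$. The same argument, with $Z,Z^0$ in place of $T_{\mathcal W},T^0$, applies to $[Q,Z]$. ∎

The operator $T_{\mathcal W}-Z$ still couples the two sides of the gap through the gliding modes. Here the vanishing of $u$ on the wall is decisive.

**Lemma 3.3.** *The operator $M=P^+(T_{\mathcal W}-Z)P^-$ satisfies*

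$$|\langle Mw,w'\rangle|\le(C\delta^{1/8}+C_\delta\ell^{-1/4})\|w\|_\theta\|w'\|_\theta .$$

*Proof.* We may assume $w=\Pi P^-w$ and $w'=\Pi P^+w'$. The relevant entries of $M$ are $(1-\chi_a\chi_b)T_{ab}$. Split $\mathcal W$ into

$$\mathcal O=\{|n-\ell|>\delta\ell/2\},\qquad\mathcal G=\{|n-\ell|\le\delta\ell/2,\ |m|>(1-5\delta)\ell\},$$

and the remaining set $\mathcal C$.

On $\mathcal O$ we have $d_a\ge\ell^2/C_\delta$. Since $\|M\|\le C\ell$, it follows from (2.9) that the entries with an index in $\mathcal O$ contribute at most $C_\delta\ell^{-1/4}\|w\|_\theta\|w'\|_\theta$.

If neither index is in $\mathcal O$ and one is in $\mathcal C$, then either $\chi_a\chi_b=1$ or $|k|\ge\delta\ell$. These entries form a matrix with $N_\infty\le C_\delta\ell^{-2}$, to which (3.7) applies.

It remains to consider $w,w'$ supported in $\mathcal G$. Multiplication of the coefficients by $\chi_a$ does not increase $\|\cdot\|_\theta$, so it suffices to estimate $\langle Tw,w'\rangle$. Using $|u|\le Cx_3$ and the third line of (2.8), we get

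$$|\langle Tw,w'\rangle|\le C\|w\|_1\|x_3\omega'\|\le C\ell^{1/2}\|w\|_\theta\|x_3\omega'\|.$$

Let $w'_n$ be the part of $w'$ in the $n$-th cluster. Here $n>\ell$, and $\alpha_a^2\le6\delta$ on the support of $w'_n$. Multiplication by $x_3$ preserves the orthogonality of different values of $m$. So Proposition 2.2(4) and the second line of (2.8) give

$$\|x_3\operatorname{curl}w'_n\|^2\le C\sum_m\alpha_{(n,m)}^2|w'_{nm}|^2\le C\delta^{1/2}\ell^{-1}\|w'_n\|_\theta^2 .$$

We use this for $\ell<n\le\ell+j_0$. For larger $n$ we use $d_a\ge\ell j_0/4$. Thus

$$\|x_3\omega'\|\le C\big(j_0^{1/2}\delta^{1/4}+j_0^{-1/2}\big)\ell^{-1/2}\|w'\|_\theta .$$

The choice $j_0=\lceil\delta^{-1/4}\rceil$ finishes the proof. ∎

Together, these lemmas give the averaging result.

**Proposition 3.4.** *Given $C_1$ and $\varepsilon>0$, there is $\delta$ such that the following holds for all large $\ell$. For every real $u\in V$ with $\|u\|_{C^{10}}\le C_1$ there is a real skew-adjoint operator $K=\Pi K\Pi$, commuting with $P^\pm$, such that $\|K\|\le C\ell$ and*

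$$\|e^{-Q(u)}(A+T(u))e^{Q(u)}w-(A+K)w\|_\theta^*\le\varepsilon\|w\|_\theta,\qquad w\in D(A).$$

*Proof.* By Taylor's formula and (3.5),

$$e^{-Q}(A+T_{\mathcal W})e^Q=A+T_{\mathcal W}-Z+\int_0^1e^{-sQ}\,[T_{\mathcal W}-(1-s)Z,\,Q]\,e^{sQ}\,ds .$$

By Lemma 3.2, (3.6) and (3.7), the integral has norm at most $C_\delta\ell^{-1/4}\log^2\ell$ from $\|\cdot\|_\theta$ to $\|\cdot\|_\theta^*$. Put

$$K=P^+(T_{\mathcal W}-Z)P^++P^-(T_{\mathcal W}-Z)P^-.$$

Then $T_{\mathcal W}-Z-K=M-M^*$, with $M$ as in Lemma 3.3.

Finally, $(I-\Pi)e^{\pm Q}=I-\Pi$ and $T$ is skew-symmetric, so

$$\langle e^{-Q}(T-T_{\mathcal W})e^Qw,w'\rangle=\langle T(I-\Pi)w,e^{-Q}w'\rangle-\langle\Pi e^Qw,T(I-\Pi)w'\rangle .$$

Outside $\mathcal W$ we have $\lambda_a\le C_\delta d_a$, whence $\|T(I-\Pi)w\|_0\le C_\delta\|w\|_\theta$. By (2.9), the last expression is bounded by $C_\delta\ell^{-1/4}\|w\|_\theta\|w'\|_\theta$.

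The total error is therefore at most $C\delta^{1/8}+C_\delta\ell^{-1/4}\log^2\ell$. Choose first $\delta$ and then $\ell$. ∎

## 4. Existence of the inertial manifolds

From now on all spaces are real. Since $Q(u)$ has been estimated only for smooth $u$, we need a smoothing operator.

The space $W=H^{192}\cap V$ is densely and compactly embedded in $H$. So $H$ has an orthonormal basis $(\phi_i)$ which is also an orthogonal basis of $W$, with $\|\phi_i\|_W\to\infty$. Let $R$ be the projection onto the span of those $\phi_i$ with $\|\phi_i\|_W\le\ell^2$. The interpolation inequality $\|v\|_{C^{10}}\le C\|v\|^{15/16}\|v\|_W^{1/16}$ gives

$$\|Rw\|_{C^{10}}\le C\ell^{1/8}\|w\|_{-1},\qquad\|u-Ru\|_{C^{10}}\le C\ell^{-15/8}\|u\|_W.\tag{4.1}$$

Recall that $\mathcal A$ and $\mathcal F(\mathcal A)$ are bounded in $W$. Hence there is $C_1$, independent of $\delta$ and $\ell$, such that every $u\in\mathcal A$ satisfies

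$$\|Ru\|_{C^{10}}+\|R\mathcal F(u)\|_{C^{10}}+\ell^{15/8}\|u-Ru\|_0+\ell\|\Pi u\|_0+\|\Pi\mathcal F(u)\|_0<C_1.\tag{4.2}$$

The operators $R$ and $\Pi$ only involve $L^2$-pairings with finitely many elements of $V$, so $R\mathcal F$ and $\Pi\mathcal F$ extend continuously to $V$. Thus (4.2) defines a bounded open neighbourhood $\mathcal N$ of $\mathcal A$ in $V$.

We fix the remaining constants in the following order:

$$C_2=C_0C_1,\qquad\kappa=\tfrac14e^{-2C_2},\qquad\varepsilon=\kappa^2/16 .$$

Then we take $\delta$ from Proposition 3.4, and finally $\ell$ large. Constants $C$ remain independent of $\ell$, while constants $C_\ell$ may depend on it. For $u\in\mathcal N$ put

$$E(u)=e^{-Q(Ru)},\qquad\Psi(u)=E(u)u.$$

We also set $J=\kappa^{-1}P^+-\kappa P^-$.

We have $\|Q(Ru)\|\le C_2$ and $E(u)-I=\Pi(E(u)-I)\Pi$. The eigenvalues with indices in $\mathcal W$ are comparable to each other. Hence $E(u)^{\pm1}$ are bounded in $H$, $V$ and $D(A)$, uniformly in $\ell$.

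For $u_1,u_2\in\mathcal N$ we write

$$E_i=E(u_i),\qquad w=u_1-u_2,\qquad z=\Psi(u_1)-\Psi(u_2).$$

By (4.1) and (4.2),

$$z=E_1w+\rho,\qquad\rho=(E_1-E_2)\Pi u_2,\qquad\|\rho\|_0\le C\ell^{-7/8}\|w\|_{-1}.\tag{4.3}$$

So $\Psi$ is bi-Lipschitz in the norms of $H$ and of $V$. Likewise $D\Psi(u)=E(u)+O(\ell^{-7/8})$ is invertible on both spaces. Hence $\Psi$ is a diffeomorphism of $\mathcal N$ onto an open subset of $V$. Note that $\Psi-I$ takes values in the range of $\Pi$, a finite-dimensional subspace of $D(A)$.

In the variable $v=\Psi(u)$, equation (2.2) becomes

$$v_t+Av=G(v),\qquad G(\Psi(u)):=A\Psi(u)+D\Psi(u)\mathcal F(u).\tag{4.4}$$

The map $G$ is defined on $\Psi(\mathcal N)\cap D(A)$ and takes values in $H$.

**Lemma 4.1.** *Let $v_1,v_2\in\Psi(\mathcal N)\cap D(A)$, $z=v_1-v_2$ and $g=G(v_1)-G(v_2)$. Then*

$$\langle g,Jz\rangle\le\tfrac\kappa4\|z\|_\theta^2,\qquad\|g\|_\theta^*\le C_\ell\|z\|_\theta .$$

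*Proof.* Let $v_i=\Psi(u_i)$ and $y=E_1w$. The norms $\|w\|_s$ and $\|y\|_s$ are comparable for $s=-1,0,1$. So (2.9) and (4.3) give

$$\|w\|_{-1}\le C\ell^{-1}\|y\|_\theta,\quad\|w\|_0\le C\|y\|_\theta,\quad\|w\|_1\le C\ell^{3/4}\|y\|_\theta,\quad\|\rho\|_0\le C\ell^{-15/8}\|y\|_\theta.\tag{4.5}$$

Since $\rho=\Pi\rho$, we have $\|\rho\|_\theta\le C\ell\|\rho\|_0$. Therefore $\|y\|_\theta\le2\|z\|_\theta$ for large $\ell$.

Write $\dot u_i=\mathcal F(u_i)$, $\dot w=\dot u_1-\dot u_2$ and $\dot E_i=DE(u_i)\dot u_i$. Then $\dot w=-(A+T(Ru_1))w-r$, where

$$r=\big(B(Ru_1,w)-T(Ru_1)w\big)+B(w,Ru_2)+B_0w+B(u_1-Ru_1,w)+B(w,u_2-Ru_2).$$

By Lemma 2.1, (2.3), (4.2) and (4.5),

$$\|r\|_{-1}\le C\|w\|_{-1}+C\ell^{-15/8}\|w\|_1\le C\ell^{-1}\|y\|_\theta.\tag{4.6}$$

In particular, $\|\dot w\|_{-1}\le C\|w\|_1$.

Let $K$ be the operator which Proposition 3.4 associates with $Ru_1$. A direct computation gives

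$$g+Kz=-\big(E_1(A+T(Ru_1))E_1^{-1}-A-K\big)y-E_1r+r',$$

where

$$r'=(A+K)\rho+\dot E_1w+(E_1-E_2)\Pi\dot u_2+(\dot E_1-\dot E_2)\Pi u_2 .$$

By Lemma 3.2, (4.1) and (4.2),

$$\|\dot E_1\|\le C,\qquad\|E_1-E_2\|\le C\ell^{1/8}\|w\|_{-1},\qquad\|\dot E_1-\dot E_2\|\le C\ell^{1/8}(\|w\|_{-1}+\|\dot w\|_{-1}).$$

Estimating the four terms of $r'$ in order, we find

$$\|r'\|_0\le C\big(\ell^{1/8}+1+\ell^{-7/8}+\ell^{-1/8}\big)\|y\|_\theta .$$

Proposition 3.4, (4.6) and (2.10) now yield, for large $\ell$,

$$\|g+Kz\|_\theta^*\le(\varepsilon+C\ell^{-1/8})\|y\|_\theta\le\tfrac{\kappa^2}4\|z\|_\theta .$$

This proves the second assertion. The first follows from $\langle Kz,Jz\rangle=0$ and $\|Jz\|_\theta\le\kappa^{-1}\|z\|_\theta$. ∎

To extend $G$ we use Kirszbraun's theorem in its Hilbert space form [15]: a $1$-Lipschitz map from any subset of a Hilbert space into a Hilbert space has a $1$-Lipschitz extension to the whole space.

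**Lemma 4.2.** *The map $G$ has a globally Lipschitz extension $G:D(A)\to H$ such that*

$$\langle G(v_1)-G(v_2),J(v_1-v_2)\rangle\le\tfrac\kappa2\|v_1-v_2\|_\theta^2\quad\text{for all }v_1,v_2\in D(A).\tag{4.7}$$

*Proof.* By Lemma 4.1 there is $\mu>0$ such that, on the original domain,

$$\langle g,Jz\rangle+\mu(\|g\|_\theta^*)^2\le\tfrac\kappa2\|z\|_\theta^2 .$$

Completing the square, we see that this is equivalent to

$$\big(\|2\mu g+|A-\theta|Jz\|_\theta^*\big)^2\le2\mu\kappa\|z\|_\theta^2+\|Jz\|_\theta^2 .$$

The right side is the square of an equivalent Hilbert norm on $D(A)$. For this norm, the map $2\mu G+|A-\theta|J$ is $1$-Lipschitz into $(H,\|\cdot\|_\theta^*)$. Extend it by Kirszbraun's theorem and solve for $G$. Both inequalities then hold on all of $D(A)$. ∎

We solve the extended equation in exponentially weighted $L^2$-spaces, as in Miklavčič's version [9] of the Lyapunov–Perron method. For $I=(-\infty,0]$ or $I=\mathbb R$, let $\mathcal X(I)$ be the space of all $v$ such that

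$$e^{\theta t}v\in L^2(I;D(A))\cap H^1(I;H).$$

For such $v$, the function $e^{\theta t}v$ is continuous in $V$ and tends to zero at infinity.

**Lemma 4.3.** *Let $\mathcal H(t,\cdot):D(A)\to H$ be measurable in $t$ and uniformly Lipschitz. Assume that it satisfies (4.7) and that $e^{\theta t}\mathcal H(t,0)\in L^2(I;H)$. Consider the equation $v_t+Av=\mathcal H(t,v)$.*

1. *If $I=(-\infty,0]$, then for each $p\in P^-V$ there is a unique solution in $\mathcal X(I)$ with $P^-v(0)=p$. The difference $z$ of any two solutions in $\mathcal X(I)$ satisfies $\|P^+z(0)\|_0\le\kappa\|P^-z(0)\|_0$.*
2. *If $I=\mathbb R$, there is a unique solution in $\mathcal X(I)$, and*
$$\sup_te^{\theta t}\|v(t)\|_0\le C_\ell\|e^{\theta t}\mathcal H(t,0)\|_{L^2(\mathbb R;H)},$$
*where $C_\ell$ depends on $\mathcal H$ only through its Lipschitz constant.*

*Proof.* For $s\in[0,1]$ and $e^{\theta t}h\in L^2(I;H)$, consider

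$$v_t+Av=s\mathcal H(t,v)+h.\tag{4.8}$$

Let $z$ be the difference of two solutions, corresponding to $h_1$ and $h_2$. We have $\langle(A-\theta)z,Jz\rangle\ge\kappa\|z\|_\theta^2$. So (4.7) and Young's inequality give

$$\frac12\frac d{dt}\big(e^{2\theta t}\langle Jz,z\rangle\big)+\frac\kappa4e^{2\theta t}\|z\|_\theta^2\le\kappa^{-3}e^{2\theta t}\big(\|h_1-h_2\|_\theta^*\big)^2.\tag{4.9}$$

If $I=\mathbb R$, or if $I=(-\infty,0]$ and $P^-z(0)=0$, integration yields

$$\int_Ie^{2\theta t}\|z\|_\theta^2\,dt\le4\kappa^{-4}\int_Ie^{2\theta t}\big(\|h_1-h_2\|_\theta^*\big)^2dt.\tag{4.10}$$

This proves uniqueness.

For $s=0$, equation (4.8) is solved mode by mode, with the prescribed value $p$ in case (1), since $\theta$ is not in the spectrum of $A$. Suppose it is solvable for some $s$ and all $h$. Treat $(s'-s)\mathcal H(t,v)$ as part of $h$. By (4.10) and the contraction principle, the equation is solvable for $s'$ whenever $|s'-s|$ is below a threshold independent of $s$. After finitely many steps we reach $s=1$.

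For $h_1=h_2$, integration of (4.9) over $(-\infty,0]$ gives $\langle Jz(0),z(0)\rangle\le0$. This is the inequality in (1).

For (2), compare $v$ with the zero function, which solves (4.8) for $s=1$ and $h=-\mathcal H(t,0)$. Then (4.10) and the equation bound the norm of $v$ in $\mathcal X(\mathbb R)$, and hence the supremum. ∎

We are ready for the main result. We state it for $\nu=1$; in the original time variable, the rate $\theta$ becomes $\nu\theta$.

**Theorem 4.4.** *Let $f\in C^\infty(\overline\Omega)$, $c_0\in\mathbb R$ and $c_1\in\{0,1,2\}$. For every sufficiently large integer $\ell$, let $P^-$ be the projection onto the first $\ell(\ell-1)/2$ Stokes modes. There are an open set $\mathcal D\subset P^-V$ and a map $\Phi:\mathcal D\to P^+V$, Lipschitz in the norm of $V$ with a constant independent of $\ell$, whose graph*

$$\mathcal M=\{p+\Phi(p):p\in\mathcal D\}$$

*has the following properties.*

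1. *$\mathcal A\subset\mathcal M$, and $S(t)\mathcal M\subset\mathcal M$ for all $t\ge0$.*
2. *For every bounded set $\mathcal B\subset H$ there are $t_*$ and $C_*$ such that, for each $u_0\in\mathcal B$, some $\bar u_0\in\mathcal M$ satisfies*

$$\|S(t_*+t)u_0-S(t)\bar u_0\|_{V}\le C_*e^{-\theta t}\quad\text{for all }t\ge0,\qquad\theta=\ell(\ell+1)+\tfrac14\ell^{1/2}.$$

*On $\mathcal M$, system (1.1) is equivalent to the ordinary differential equation $\dot p=P^-\mathcal F(p+\Phi(p))$, whose right-hand side is Lipschitz.*

*Proof.* Consider (4.4) with the extended $G$. Let $\Sigma$ be the set of values $v(0)$ of its solutions in $\mathcal X((-\infty,0])$. By Lemma 4.3, $\Sigma$ is the graph of a $\kappa$-Lipschitz map from $P^-V$ to $P^+V$. Put

$$\mathcal U=\{u\in V:S(t)u\in\mathcal N\text{ for all }t\ge0\},\qquad\mathcal M=\mathcal U\cap\Psi^{-1}(\Sigma).$$

The set $\mathcal U$ is positively invariant, contains $\mathcal A$, and absorbs the bounded subsets of $H$. It is open in $V$: every ball stays in $\mathcal N$ after a finite time, and up to that time solutions depend continuously on their data.

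*Invariance.* The map $\Psi$ sends each complete trajectory in $\mathcal A$ to a solution of (4.4) which is bounded in $D(A)$. Its restriction to $(-\infty,0]$ lies in $\mathcal X((-\infty,0])$. Hence $\mathcal A\subset\mathcal M$.

If $u\in\mathcal M$, the backward solution ending at $\Psi(u)$ can be continued for $t\geq0$ by $\Psi(S(t)u)$. Translating time, we get $\Psi(S(t)u)\in\Sigma$. This proves (1).

*The graph property.* Let $u_1,u_2\in\mathcal M$. Use the notation of (4.3) and put $z^\pm=P^\pm z$. Then $\|z^+\|_0\le\kappa\|z^-\|_0$. For large $\ell$, (4.3) also gives $\|\rho\|_0\le\kappa\|z^-\|_0$. Now

$$w=e^{Q(Ru_1)}(z^-+z^+-\rho),$$

and $Q(Ru_1)$ is self-adjoint with norm at most $C_2$. Therefore $\|w\|_0\le2e^{C_2}\|z^-\|_0$, and

$$\langle P^-w,z^-\rangle\ge(e^{-C_2}-2\kappa e^{C_2})\|z^-\|_0^2=\tfrac12e^{-C_2}\|z^-\|_0^2 .$$

It follows that $\|w\|_0\le\kappa^{-1}\|P^-w\|_0$. So $\mathcal M$ is the graph of a $\kappa^{-1}$-Lipschitz map $\Phi$ on $\mathcal D=P^-\mathcal M$.

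Moreover, $\mathcal M$ is homeomorphic to $\Sigma\cap\Psi(\mathcal U)$, which is relatively open in $\Sigma$. By invariance of domain, $\mathcal D$ is open. Since $\mathcal M$ is bounded and $P^-\mathcal F$ is Lipschitz on bounded subsets of $V$, the last assertion of the theorem follows as well.

*Tracking.* Let $\eta>0$ be small. After a time depending only on $\mathcal B$, $\eta$ and $\ell$, every solution $u$ starting in $\mathcal B$ remains in $\mathcal U$ and within distance $\eta$ of $\mathcal A$ in $V$. Take this time as the origin. Let $a(t)$ be a complete trajectory in $\mathcal A$ with $\|u(0)-a(0)\|_0\le\eta$. Define

$$
v^*(t)=\begin{cases}\Psi(a(t)),&t\le0,\\(1-t)\Psi(a(t))+t\,\Psi(u(t)),&0\le t\le1,\\\Psi(u(t)),&t\ge1,\end{cases}
$$

and set

$$\mathcal H(t,z)=G(v^*(t)+z)-v^*_t(t)-Av^*(t).$$

Then $\mathcal H(t,0)$ vanishes outside $[0,1]$. On $[0,1]$ it equals

$$G(v^*)-(1-t)G(\Psi(a))-t\,G(\Psi(u))-\big(\Psi(u)-\Psi(a)\big).$$

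Its norm in $H$ is at most $C_\ell\|u(t)-a(t)\|_1$, so its norm in $L^2(0,1;H)$ is at most $C_\ell\eta$.

Lemma 4.3(2) provides $z\in\mathcal X(\mathbb R)$ such that $\bar v=v^*+z$ solves the extended equation (4.4) on $\mathbb R$ and

$$\|z(t)\|_0\le C_\ell\,\eta\,e^{-\theta t}.$$

By the definition of $\Sigma$, we have $\bar v(t)\in\Sigma$ for all $t$. The open set $\Psi(\mathcal U)$ contains the compact set $\Psi(\mathcal A)$. So, if $\eta$ is small enough, $\bar v(t)\in\Psi(\mathcal U)$ for all $t\ge1$. For these $t$ we can define $\bar u(t)=\Psi^{-1}(\bar v(t))\in\mathcal M$.

The map $\Psi^{-1}$ is Lipschitz in the norm of $H$, and $\bar u-\bar v$ takes values in the range of $\Pi$. Hence $\bar u$ belongs locally to $L^2(D(A))\cap H^1(H)$. The chain rule and (4.4) give

$$D\Psi(\bar u)\big(\bar u_t-\mathcal F(\bar u)\big)=0 .$$

Thus $\bar u$ solves (2.2) for $t\ge1$. Finally, for $t\ge1$,

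$$\|u(t)-\bar u(t)\|_0\le C\|z(t)\|_0\le C_\ell\,\eta\,e^{-\theta t}.$$

This proves (2), with $\bar u_0=\bar u(1)$. ∎

## References

[1] P. Constantin and C. Foias, *Navier–Stokes Equations*, University of Chicago Press, 1988.

[2] C. Foias, G. R. Sell and R. Temam, Inertial manifolds for nonlinear evolutionary equations, *J. Differential Equations* 73 (1988), 309–353.

[3] B. Ingimarson, I. Kukavica and Q. Xu, Inertial manifolds for higher-order equations on the circle and the Navier–Stokes equations on the sphere, arXiv:2612.41580.

[4] A. Kostianko, X. Li, C. Sun and S. Zelik, Inertial manifolds via spatial averaging revisited, arXiv:2006.15663.

[5] A. Kostianko and S. Zelik, Inertial manifolds for 1D reaction-diffusion-advection systems. Part I: Dirichlet and Neumann boundary conditions, *Commun. Pure Appl. Anal.* 16 (2017).

[6] A. Kostianko and S. Zelik, Kwak transform and inertial manifolds revisited, *J. Dynam. Differential Equations* 34 (2022).

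[7] I. Kukavica, Fourier parametrization of attractors for dissipative equations in one space dimension, *J. Dynam. Differential Equations* 15 (2003).

[8] J. Mallet-Paret and G. R. Sell, Inertial manifolds for reaction diffusion equations in higher space dimensions, *J. Amer. Math. Soc.* 1 (1988), 805–866.

[9] M. Miklavčič, A sharp condition for existence of an inertial manifold, *J. Dynam. Differential Equations* 3 (1991), 437–456.

[10] G. J. Minty, Monotone (nonlinear) operators in Hilbert space, *Duke Math. J.* 29 (1962), 341–346.

[11] F. W. J. Olver et al. (eds.), *NIST Handbook of Mathematical Functions*, Cambridge University Press, 2010.

[12] J. C. Robinson, Attractors and finite-dimensional behaviour in the 2D Navier–Stokes equations, *ISRN Math. Anal.* (2013).

[13] Z. Rudnick and I. Wigman, On the Robin spectrum for the hemisphere, arXiv:2008.12964.

[14] R. Temam, *Infinite-Dimensional Dynamical Systems in Mechanics and Physics*, 2nd ed., Springer, 1997.

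[15] F. A. Valentine, A Lipschitz condition preserving extension for a vector function, *Amer. J. Math.* 67 (1945), 83–93.

[16] A. Weinstein, Asymptotics of eigenvalue clusters for the Laplacian plus a potential, *Duke Math. J.* 44 (1977), 883–892.

[17] S. Zelik, Inertial manifolds and finite-dimensional reduction for dissipative PDEs, *Proc. Roy. Soc. Edinburgh Sect. A* 144 (2014), 1245–1327.
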